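\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Lemma}[Proposition]{Lemma}

\theoremstyle{definition}
\newtheorem{ex}[Proposition]{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\FF}{\mathbb F}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\Y}{\mathcal Y}
\newcommand{\X}{\mathcal X}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}

\numberwithin{equation}{section}

\begin{document}

\title[M\"obius functions of lattices]
{An almost polynomial bound for M\"obius functions of lattices,
with applications to inclusion-exclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the M\"obius function of a lattice with $n$ elements has
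absolute value at most $n^{(\log\log n)^{o(1)}}$. Subspace lattices reach
$n^{2-o(1)}$, so this determines the exponent in an extremal problem of
Lov\'asz and Stanley up to a factor $(\log\log n)^{o(1)}$.

As a consequence, every set system whose Venn diagram has $m$ regions admits
an inclusion-exclusion formula with at most $m$ terms and with coefficients
of total size $m^{(\log\log m)^{o(1)}}$. Similar bounds follow for sparse
bounded polynomials and for multigraded Hilbert series.

Whether the exponent can be made constant remains undecided. This and some
related questions are collected in the last section.
\end{abstract}

\maketitle

\section{Introduction} \label{intro}

We estimate how much M\"obius inversion over a finite lattice can magnify a
function. The question behind the paper is: ``{\it How large can
$|\mu(\hat{0},\hat{1})|$ be for a lattice with $n$ elements?}'' It is posed
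in the exercises to Chapter 3 of Stanley's book \cite{St}, where it is
credited to Lov\'asz. The lattices of subspaces of finite vector spaces give
the value $n^{2-o(1)}$, and no examples of faster growth are known.

For arbitrary bounded posets the maximum is exponential in $n$. It was
determined by Ziegler \cite{Z}, who also proved a subexponential bound for
lattices. Quasi-polynomial bounds can be extracted from later work in other
areas. The inclusion-exclusion formulas of Goaoc, Matou\v{s}ek, Pat\'ak,
Safernov\'a and Tancer \cite{GMPST} give $n^{O(\log^2 n)}$, and the partial
identification method of Wigderson and Yehudayoff \cite{WY} gives
$n^{O(\log n)}$. We know of no better bound for general lattices in the
literature.

Here the exponent is lowered to a function that grows more slowly than every
positive power of $\log\log n$. We do not obtain a constant exponent.

\medskip

We now state the results. Logarithms are natural, and for $m \geq 16$ we put
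$$E(m) := \min_{k \geq 1}\; (17k)^{2k+6}\,(\log\log m)^{1/k},$$
where $k$ runs over the positive integers. Thus
$E(m) = O_\varepsilon((\log\log m)^{\varepsilon})$ for every
$\varepsilon > 0$. More precisely, if $x = \log\log\log m$ is large, then the
choice $k = \lceil \sqrt{x/\log x}\, \rceil$ shows that
$E(m) \leq \exp(O(\sqrt{x \log x}\,))$.

\medskip

\noindent {\sf M\"obius inversion on lattices:}
A function on a finite poset is determined by its sums over principal
filters. For lattices it is also bounded in terms of these sums, with a
factor that depends only on the size of its support.

\begin{Theorem} \label{main}
Let $L$ be a finite lattice and let $\ph : L \rightarrow \RR$ be nonzero at
no more than $m$ elements, where $m \geq 16$. Then
$$\max_{x \in L} |\ph(x)| \;\leq\; m^{E(m)} \cdot
\max_{y \in L} \Big| \sum_{x \geq y} \ph(x) \Big| .$$
\end{Theorem}

\begin{Corollary} \label{moebius}
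If $L$ is a lattice with at most $n$ elements, $n \geq 16$, then
$$|\mu(\hat{0},\hat{1})| \leq n^{E(n)} = n^{(\log\log n)^{o(1)}}.$$
The same bound holds for every finite lattice in which at most $n$ elements
$x$ satisfy $\mu(x,\hat{1}) \neq 0$.
\end{Corollary}

\medskip

\noindent {\sf Inclusion-exclusion formulas:}
Let $F_1, \ldots, F_N$ be sets. The {\em regions} of their Venn diagram are
the nonempty classes into which $F_1 \cup \cdots \cup F_N$ is divided by
membership in the $F_i$. An {\em inclusion-exclusion formula} for these sets
is an identity of indicator functions
\begin{equation} \label{ie}
\mathbf{1}_{F_1 \cup \cdots \cup F_N} =
\sum_{\emptyset \neq T \subseteq \{1,\ldots,N\}} \alpha_T\,
\mathbf{1}_{\bigcap_{i \in T} F_i}, \qquad \alpha_T \in \RR .
\end{equation}
It is shown in \cite{GMPST} that if there are $m$ regions, then one can
achieve $\sum |\alpha_T| \leq m^{O(\log^2 N)}$, even with all
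$\alpha_T \in \{0,\pm 1\}$, and that $m^{2-\varepsilon}$ is sometimes
unavoidable. A formula with at most $m$ terms is also given there, but its
coefficients can be exponentially large. We obtain few terms and small
coefficients at the same time.

\begin{Corollary} \label{sieve}
Let $m \geq 16$. Every family of sets whose Venn diagram has fewer than $m$
regions has an inclusion-exclusion formula with fewer than $m$ nonzero
coefficients and with $\sum_T |\alpha_T| \leq m^{E(m)}$.
\end{Corollary}

\medskip

\noindent {\sf Polynomials with few terms:}
Applying Theorem \ref{main} to products of chains gives two bounds in which
the number of variables does not appear.

\begin{Corollary} \label{sparse}
Let $f \in \RR[t_1,\ldots,t_d]$ have at most $m$ terms, where $m \geq 16$.
Assume that one of the following holds:
\begin{itemize}
\item[(i)] $f$ is multilinear and $|f| \leq 1$ on $\{0,1\}^d$;
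\item[(ii)] $f/\prod_{i}(1-t_i)$ is the $\NN^d$-graded Hilbert series of
$\FF[t_1,\ldots,t_d]/I$, for a field $\FF$ and a monomial ideal $I$.
\end{itemize}
Then all coefficients of $f$ have absolute value at most $m^{E(m)}$.
\end{Corollary}

Theorem \ref{main} and Corollary \ref{moebius} are proved in Section
\ref{proofs}, using two tools that are prepared in Section \ref{tools}. The
other corollaries are derived in Section \ref{applications}.

\section{Tools from Combinatorics and Linear Algebra} \label{tools}

The work takes place in the Boolean lattice $2^V$ of subsets of a finite
{\em ground set} $V$. We first fix notation. All functions are real-valued.

For $T \subseteq V$ the {\em monomial} $x^T$ is the function on $2^V$ with
$x^T(S) = 1$ if $T \subseteq S$, and $x^T(S) = 0$ otherwise. Every function
$g$ on $2^V$ has a unique expansion $g = \sum_T c_T x^T$, and we call
$\wt(g) := \sum_T |c_T|$ its {\em weight}. For a function $\ph$ on $2^V$ let
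$$B(\ph) := \max_{T \subseteq V} \Big| \sum_{S \supseteq T} \ph(S) \Big|.$$
Since $x^T x^{T'} = x^{T \cup T'}$, pointwise products satisfy
\begin{equation} \label{algebra}
\wt(gg') \leq \wt(g)\wt(g') \qquad \mbox{and} \qquad
B(g\ph) \leq \wt(g)\, B(\ph).
\end{equation}
Also, $|g(S)| \leq \wt(g)$ for all $S$.

For $0 < p \leq 1$ we write $\|\ph\|_p = (\sum_S |\ph(S)|^p)^{1/p}$, and
$\|\ph\|_\infty = \max_S |\ph(S)|$. If $\ph \neq 0$ then $B(\ph) > 0$, as one
sees by taking for $T$ a maximal set in the support. In this case we define
the {\em excess} and the {\em $p$-spread} of $\ph$ by
$$h(\ph) := \log \frac{\|\ph\|_\infty}{B(\ph)}, \qquad
\la_p(\ph) := \log \frac{\|\ph\|_p}{\|\ph\|_\infty}.$$
The spread $\la_p(\ph)$ is a nonincreasing function of $p$. If the support of
$\ph$ has at most $m$ members, then
\begin{equation} \label{spread}
0 \leq \la_p(\ph) \leq (\log m)/p.
\end{equation}

For disjoint sets $T,R \subseteq V$ let
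$$[T,R] := x^T \prod_{a \in R} (1 - x^{\{a\}}).$$
This is the indicator function of the sets that contain $T$ and avoid $R$.
In particular, the indicator function of a single set $S$ is
$[S, V \setminus S]$. Its weight is at most $2^{|V|}$, and therefore
\begin{equation} \label{trivial}
h(\ph) \leq |V| \log 2 .
\end{equation}

The {\em minor} $\ph_{T,R}$ of $\ph$ is the function on $2^R$ defined by
$$\ph_{T,R}(A) := \sum_{S \supseteq T,\; S \cap R = A} \ph(S).$$
Its support has no more members than that of $\ph$, and its value at
$\emptyset$ is $\sum_S \ph(S)\,[T,R](S)$. The sum of $\ph_{T,R}$ over the
sets containing $A$ equals the sum of $\ph$ over the sets containing
$T \cup A$. Together with the inequality $|a+b|^p \leq |a|^p + |b|^p$ this
gives
\begin{equation} \label{minor}
B(\ph_{T,R}) \leq B(\ph) \qquad \mbox{and} \qquad
\|\ph_{T,R}\|_p \leq \|\ph\|_p \quad (0 < p \leq 1).
\end{equation}

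\medskip

Our first tool makes the ground set smaller. It combines the greedy
construction of a hitting set with deletion and contraction. Related uses of
small hitting sets, and of coordinates that cut down a family quickly, are
found in \cite{GMPST} and \cite{WY}, respectively.

\begin{Proposition} \label{rewrite}
Let $\ell \geq 1$ and $\kappa > 1$ be real numbers with
$|V| \leq \kappa^3 \ell$. Let $\F \subseteq 2^V$ have at most $e^\ell$
members and let $S_0 \in \F$. Then the indicator function of $S_0$ agrees on
$\F$ with a sum of at most $e^{4\ell}$ functions $\pm [T,R]$, each having
$|R| \leq 3\kappa^2\ell$.
\end{Proposition}

\begin{proof}
We may assume that $S_0 = \emptyset$. In general one applies this case to the
family $\{S \setminus S_0 \mid S_0 \subseteq S \in \F\}$ on
$V \setminus S_0$, and multiplies the result by $x^{S_0}$.

Call $S \in \F$ {\em large} if $|S| > \kappa\ell$. A large set has more than
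$\kappa^{-2}|V|$ elements. So, for any nonempty collection of large sets,
some element of $V$ lies in more than a fraction $\kappa^{-2}$ of them.
Choose such elements one at a time, always for the large sets not yet met.
Since $e^\ell (1-\kappa^{-2})^{\lceil \kappa^2\ell \rceil} < 1$, this
produces a set $H$ that meets all large sets and has
$|H| \leq \lceil \kappa^2\ell \rceil \leq 2\kappa^2\ell$.

Let $n(T)$ be the number of members of $\F$ that contain $T$ and avoid $H$.
We rewrite the indicator function $[\emptyset,V]$ of $\emptyset$ as a sum of
terms $\pm[T,H \cup Q]$, with $T$, $H$, $Q$ pairwise disjoint. At the start
there is one term, with $T = \emptyset$ and $Q = V \setminus H$. A term with
$n(T) = 0$ vanishes on $\F$ and is discarded. Suppose that a term has
$n(T) > 0$ and $|Q| > \kappa^2\ell$. The sets counted by $n(T)$ are not
large, so
$$\sum_{a \in Q} n(T \cup \{a\}) \leq \kappa\ell \, n(T).$$
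Hence there is $a \in Q$ with $n(T \cup \{a\}) \leq n(T)/\kappa$. We put
$Q' = Q \setminus \{a\}$ and split the term by means of the identity
$$[T, H \cup Q] = [T, H \cup Q'] - [T \cup \{a\}, H \cup Q'].$$
The process ends, because $Q$ shrinks at each splitting.

Every remaining term has $|H \cup Q| \leq 3\kappa^2\ell$ and
$1 \leq n(T) \leq \kappa^{-|T|} e^\ell$. Different terms have different sets
$T$, since after a splitting the element $a$ belongs to $T$ in all
descendants of one summand and in no descendant of the other. The number of
terms is therefore at most
$$\sum_{T \subseteq V} \big(\kappa^{-|T|} e^\ell\big)^3
= e^{3\ell}(1+\kappa^{-3})^{|V|} \leq e^{4\ell}. \qedhere$$
\end{proof}

For the application it is enough that $\ph$ has small spread. Its support
may be large.

\begin{Corollary} \label{shrink}
Let $\ell \geq 1$, $\kappa > 1$ and $|V| \leq \kappa^3\ell$. If
$\ph \neq 0$ and $\la_{1/16}(\ph) \leq 8\ell$, then $\ph$ has a minor $\psi$
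on a ground set of size at most $3\kappa^2\ell$ such that
$\|\psi\|_\infty \geq e^{-5\ell}\|\ph\|_\infty$.
\end{Corollary}

\begin{proof}
Scale $\ph$ so that $\|\ph\|_\infty = |\ph(S_0)| = 1$. Then
$\sum_S |\ph(S)|^{1/16} \leq e^{\ell/2}$. The family
$\F = \{ S \mid |\ph(S)| \geq e^{-8\ell}\}$ thus has at most $e^\ell$
members, and
$$\sum_{S \notin \F} |\ph(S)| \leq e^{-15\ell/2} e^{\ell/2} = e^{-7\ell}.$$
By Proposition \ref{rewrite} there are disjoint sets $T,R$ with
$|R| \leq 3\kappa^2\ell$ and
$|\sum_{S \in \F} \ph(S)\,[T,R](S)| \geq e^{-4\ell}$. It follows that
$|\ph_{T,R}(\emptyset)| \geq e^{-4\ell} - e^{-7\ell} \geq e^{-5\ell}$.
\end{proof}

\medskip

The second tool supplies multipliers that reduce the spread. It rests on the
fact that the zeta matrix of a poset has bounded entries and determinant $1$.
The multipliers are the least squares extremal functions known from the
theory of Christoffel functions. Comparing determinants with ellipsoids in
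this way is familiar from discrepancy theory, see Lov\'asz, Spencer and
Vesztergombi \cite{LSV} and Matou\v{s}ek, Nikolov and Talwar \cite{MNT}.

\begin{Proposition} \label{dichotomy}
Let $\U, \Y \subseteq 2^V$ with $|\U| = D \geq 1$, let $\omega$ and $\omega'$
be probability distributions on $2^V$, and let $\gamma \geq 1$. Then there
are a function $g$ with $\wt(g)^2 \leq 4D$ and a set $S_0$ with $g(S_0) = 1$
for which one of the following holds:
\begin{itemize}
\item[(a)] $S_0 \in \Y$ and $\sum_S \omega(S) g(S)^2 \leq 1/\gamma$;
\item[(b)] $S_0 \in \U$, $g(S)^2 \leq 4\gamma$ for all $S \in \Y$, and
$$\sum_S \omega(S) g(S)^2 \leq 4, \qquad
\sum_{S \in \Y} \omega'(S) g(S)^2 \leq 4\gamma/D.$$
\end{itemize}
\end{Proposition}

\begin{proof}
For $S \subseteq V$ let $v_S \in \RR^{\U}$ be the column vector
$(x^T(S))_{T \in \U}$. A vector $c \in \RR^{\U}$ defines a function
$g = \sum_{T \in \U} c_T x^T$, with $g(S) = c^{\top} v_S$ and
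$\wt(g)^2 \leq D\, c^{\top} c$. If $M$ is a positive definite matrix and
$v_{S_0} \neq 0$, then the choice
\begin{equation} \label{extremal}
c = \frac{M^{-1} v_{S_0}}{v_{S_0}^{\top} M^{-1} v_{S_0}}
\qquad \mbox{gives} \qquad g(S_0) = 1, \quad
c^{\top} M c = \frac{1}{v_{S_0}^{\top} M^{-1} v_{S_0}}.
\end{equation}

Put $A = I + \sum_S \omega(S)\, v_S v_S^{\top}$, so that
$c^{\top} A c = c^{\top} c + \sum_S \omega(S) g(S)^2$. If some $S_0 \in \Y$
has $v_{S_0}^{\top} A^{-1} v_{S_0} \geq \gamma$, then \eqref{extremal} with
$M = A$ gives $c^{\top} A c \leq 1/\gamma$. This implies the weight bound
and (a).

Assume now that $v_S^{\top} A^{-1} v_S < \gamma$ for all $S \in \Y$, and put
$$A' = A + \frac{D}{\gamma} \sum_{S \in \Y} \omega'(S)\, v_S v_S^{\top}.$$
We have $\tr A \leq 2D$ because the entries of $v_S$ are $0$ or $1$, and
$\tr(A^{-1}A') \leq 2D$ by the assumption. Both matrices have positive
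eigenvalues, so by the inequality of arithmetic and geometric means both have
determinant at most $2^D$. Hence $\det A' \leq 4^D$.

Let $Z$ be the matrix with columns $v_S$, $S \in \U$. It is the zeta matrix
of $\U$ ordered by inclusion, so $\det Z = 1$. The positive definite matrix
$Z^{\top} (A')^{-1} Z$ thus has determinant at least $4^{-D}$, and therefore
trace at least $D/4$. So there is $S_0 \in \U$ with
$v_{S_0}^{\top} (A')^{-1} v_{S_0} \geq 1/4$. Using \eqref{extremal} with
$M = A'$ we get
$$c^{\top} c + \sum_S \omega(S) g(S)^2 +
\frac{D}{\gamma} \sum_{S \in \Y} \omega'(S) g(S)^2 = c^{\top} A' c \leq 4 .$$
This gives the weight bound and the two displayed inequalities in (b).
Finally, for $S \in \Y$ the Cauchy-Schwarz inequality yields
$g(S)^2 \leq (c^{\top} A c)(v_S^{\top} A^{-1} v_S) \leq 4\gamma$.
\end{proof}

\section{Proofs and comments} \label{proofs}

Theorem \ref{main} will be deduced from the following version for Boolean
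lattices, in which the size of the ground set is taken into account.

\begin{Theorem} \label{boolean}
Let $k \geq 1$ be an integer and let $16 \leq N \leq m$. If $|V| \leq N$ and
$\ph \neq 0$ is a function on $2^V$ whose support has at most $m$ members,
then
$$h(\ph) \leq (17k)^{2k+6} (\log\log N)^{1/k} \log m .$$
\end{Theorem}

The plan is to apply Corollary \ref{shrink} about $\log\log N$ times, until
\eqref{trivial} becomes useful. This is affordable only if the spread is
small each time. When it is not, we multiply $\ph$ by a power of a function
from Proposition \ref{dichotomy}. The resulting loss of excess is charged to
a potential made up of $k+1$ different spreads.

We fix $k$, $N$ and $m$, and define
$$J = \lceil 3 \log\log N \rceil, \qquad K = \lceil J^{1/k} \rceil, \qquad
W = 8k^2 + k, \qquad \rho = 8W,$$
$$r_i = (4\rho)^{i-k-2} \quad (1 \leq i \leq k+1), \qquad
p_0 = \frac{r_1}{\rho K}, \qquad p_i = 2r_i \quad (1 \leq i \leq k),$$
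$$\ell = \frac{k \log m}{r_1 J}.$$
Then $p_0 < p_1 < \cdots < p_k < r_{k+1} \leq 1/16$, and all the numbers
$2/p_j$ are positive integers. Since $J \leq 4 \log\log N \leq 2 \log m$, we
have
\begin{equation} \label{ell}
\ell \geq k/(2r_1) \geq 1.
\end{equation}
The {\em potential} of a nonzero function $\ph$, on any ground set, is
$$\Phi(\ph) := 8k^2 \la_{p_0}(\ph) + \sum_{j=1}^k \la_{p_j}(\ph) \geq 0.$$
Note that the coefficients in this sum add up to $W$.

\begin{Lemma} \label{step}
Let $\ph \neq 0$ be a function on $2^V$ whose support has at most $m$
members, and suppose that $\la_{1/16}(\ph) > 8\ell$. Then there is a function
$\psi \neq 0$ on $2^V$, with support contained in that of $\ph$, such that
$$\Phi(\psi) \leq \Phi(\ph) - 1 \qquad \mbox{and} \qquad
h(\ph) - 4\Phi(\ph) \leq h(\psi) - 4\Phi(\psi).$$
\end{Lemma}

\begin{proof}
Scale $\ph$ so that $\|\ph\|_\infty = 1$, and abbreviate
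$\la_p = \la_p(\ph)$. It suffices to find $\psi$ and a number
$\delta \geq 2$ with
\begin{equation} \label{goal}
\Phi(\psi) - \Phi(\ph) \leq -\delta/2 \qquad \mbox{and} \qquad
h(\ph) - h(\psi) \leq 2\delta .
\end{equation}

\smallskip

\noindent {\sf Choice of a scale.}
We have $\la_{r_{k+1}} \geq \la_{1/16} > 8\ell$, whereas
$\la_{r_1} \leq (\log m)/r_1 \leq J\ell$ by \eqref{spread}. As $K^k \geq J$,
there is an index $1 \leq i \leq k$ with
\begin{equation} \label{pigeon}
\la_{r_i} \leq K \la_{r_{i+1}} .
\end{equation}
Put $q = p_i$, so that $r_i = q/2$ and $r_{i+1} = 2\rho q$.

List the support of $\ph$ as $S_1, S_2, \ldots$ in such a way that the
numbers $a_j = |\ph(S_j)|$ are nonincreasing. Thus $a_1 = 1$. Let $D$ be the
largest index with $a_D^{\rho q} \geq 1/D$, and let
$\U = \{S_1, \ldots, S_D\}$. Then
\begin{equation} \label{heavy}
|\ph(S)| \geq D^{-1/(\rho q)} \qquad \mbox{for all } S \in \U .
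\end{equation}
By the maximality of $D$ we have
$\sum_j a_j^{2\rho q} \leq D + \sum_{j > D} j^{-2} \leq 2D$, that is,
\begin{equation} \label{count}
r_{i+1} \la_{r_{i+1}} \leq \log 2D .
\end{equation}

We draw two conclusions from \eqref{count}. First,
$r_{i+1} \geq 4\rho r_1$ and $\la_{r_{i+1}} > 8\ell$, so \eqref{ell} gives
$\log 2D \geq 16\rho k$. In particular,
\begin{equation} \label{large}
\log D \geq 2 \qquad \mbox{and} \qquad 8k \leq D^{1/\rho} .
\end{equation}
Second, \eqref{pigeon} gives
$\la_{q/2} \leq K(\log 2D)/(2\rho q) \leq K (\log D)/q$, which means that
$\sum_S |\ph(S)|^{q/2} \leq D^{K/2}$. Hence the family
$$\Y = \{ S \mid |\ph(S)| \geq D^{-5K/q} \}$$
satisfies
\begin{equation} \label{tail}
\sum_{S \notin \Y} |\ph(S)|^q \leq D^{-5K/2} D^{K/2} \leq D^{-2}.
\end{equation}

For $0 \leq j \leq k$ let $\omega_j$ be the probability distribution on $2^V$
proportional to $|\ph|^{p_j}$. We apply Proposition \ref{dichotomy} to $\U$
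and $\Y$, with
$$\omega = \frac{\omega_0 + \cdots + \omega_k}{k+1}, \qquad
\omega' = \omega_i, \qquad \gamma = D^{1/(4k)},$$
and obtain $g$ and $S_0$. Let $p = p_0$ in case (a), let $p = q$ in case (b),
and put
$$\psi = g^{2/p} \ph, \qquad \delta = (\log D)/p \geq 2 .$$
Then $\psi(S_0) = \ph(S_0) \neq 0$. From \eqref{algebra} and \eqref{large} we
get
\begin{equation} \label{cost}
\wt(g^{2/p}) \leq (4D)^{1/p} \leq e^{(1+1/\rho)\delta}, \qquad
B(\psi) \leq e^{(1+1/\rho)\delta} B(\ph).
\end{equation}
With the notation $u_j = \log (\|\psi\|_{p_j}/\|\ph\|_{p_j})$ and
$s = -\log |\ph(S_0)|$ it follows that
\begin{equation} \label{balance}
\Phi(\psi) - \Phi(\ph) \leq 8k^2 u_0 + \sum_{j=1}^k u_j + Ws, \qquad
h(\ph) - h(\psi) \leq \Big(1 + \frac{1}{\rho}\Big)\delta + s .
\end{equation}
It remains to estimate $s$ and the $u_j$. Factors not exceeding $8k$ will be
absorbed by means of \eqref{large}.

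\smallskip

\noindent {\sf Case (a).}
Here $S_0 \in \Y$. Since $q \geq 2r_1 = 2\rho K p_0$, we have
$s \leq 5K(\log D)/q \leq 3\delta/\rho$. Next,
$$e^{p_0 u_0} = \sum_S \omega_0(S) g(S)^2 \leq \frac{k+1}{\gamma},
\qquad \mbox{so} \qquad
u_0 \leq \Big(\frac{1}{\rho} - \frac{1}{4k}\Big)\delta .$$
For $j \geq 1$ we bound $|g^{2/p}|$ by its weight and get
$u_j \leq (1+1/\rho)\delta$ from \eqref{cost}. Thus \eqref{balance} gives
$$\Phi(\psi) - \Phi(\ph) \leq \Big( -2k + k + \frac{4W}{\rho} \Big)\delta
\leq -\frac{\delta}{2}$$
and $h(\ph) - h(\psi) \leq (1+4/\rho)\delta \leq 2\delta$. This is
\eqref{goal}.

\smallskip

\noindent {\sf Case (b).}
Here $S_0 \in \U$, so $s \leq \delta/\rho$ by \eqref{heavy}. Since
$g^2 \leq 4D$ everywhere, \eqref{tail} shows that
\begin{equation} \label{newtail}
\sum_{S \notin \Y} |\psi(S)|^q \leq 4/D .
\end{equation}

If $j < i$, then $p_j < q$ and Jensen's inequality gives
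$$e^{p_j u_j} = \sum_S \omega_j(S) |g(S)|^{2p_j/q}
\leq \Big( \sum_S \omega_j(S) g(S)^2 \Big)^{p_j/q}
\leq (4(k+1))^{p_j/q}.$$
Hence $u_j \leq \delta/\rho$.

If $j = i$, then we use the bound for $\omega'$ on $\Y$ and \eqref{newtail}
outside $\Y$. As $\|\ph\|_q \geq 1$, we get
$$\|\psi\|_q^q \leq \frac{4\gamma}{D} \|\ph\|_q^q + \frac{4}{D}
\leq \frac{8\gamma}{D} \|\ph\|_q^q .$$
Hence $u_i \leq (1/\rho + 1/(4k) - 1)\delta$.

If $j > i$, then $p_j > q$, so \eqref{newtail} implies
$\sum_{S \notin \Y} |\psi(S)|^{p_j} \leq (4/D)^{p_j/q}$. On $\Y$ we have
$g^2 \leq 4\gamma$. As $\|\ph\|_{p_j} \geq 1$, we get
$$\|\psi\|_{p_j}^{p_j} \leq (4\gamma)^{p_j/q} \|\ph\|_{p_j}^{p_j}
+ (4/D)^{p_j/q} \leq (8\gamma)^{p_j/q} \|\ph\|_{p_j}^{p_j}.$$
Hence $u_j \leq (1/\rho + 1/(4k))\delta$.

The term $1/(4k)$ occurs for at most $k$ indices, and not for $j = 0$.
Thus \eqref{balance} gives
$$\Phi(\psi) - \Phi(\ph) \leq \Big( -1 + \frac{1}{4} + \frac{2W}{\rho} \Big)
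\delta = -\frac{\delta}{2}$$
and $h(\ph) - h(\psi) \leq (1+2/\rho)\delta \leq 2\delta$. This is again
\eqref{goal}.
\end{proof}

\noindent {\sf Proof of Theorem \ref{boolean}.}
Write $\Theta = h - 4\Phi$. Starting from $\ph$ we repeatedly replace the
current function $\chi$ by a new nonzero function $\psi$. Supports never grow
in size. There are two kinds of steps.

If $\la_{1/16}(\chi) > 8\ell$, we take $\psi$ from Lemma \ref{step}. The
ground set is unchanged and $\Theta(\chi) \leq \Theta(\psi)$. Since $\Phi$ is
nonnegative and drops by at least $1$, only finitely many steps of this kind
can follow each other.

If $\la_{1/16}(\chi) \leq 8\ell$, we pass to a minor. Suppose that the
current ground set has size at most $27\ell z$, where $z \geq 1$. Corollary
\ref{shrink} with $\kappa = 3z^{1/3}$ provides a minor $\psi$ on a ground set
of size at most $27\ell z^{2/3}$, with
$\|\psi\|_\infty \geq e^{-5\ell}\|\chi\|_\infty$. By \eqref{minor} we have
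$h(\chi) \leq h(\psi) + 5\ell$ and $\Phi(\psi) \leq \Phi(\chi) + 5W\ell$.
Hence
$$\Theta(\chi) \leq \Theta(\psi) + (20W+5)\ell .$$

At the beginning we can take $z = N$. We stop after the $J$-th step of the
second kind. Since $N^{(2/3)^J} \leq e$, the ground set then has size at most
$27e\ell$, and by \eqref{trivial} the last function has
$\Theta \leq h \leq 51\ell$. Consequently
$\Theta(\ph) \leq (20W+56)J\ell$. Moreover,
$\Phi(\ph) \leq W(\log m)/p_0$ by \eqref{spread}. Therefore
$$h(\ph) \leq \big( 4W\rho K + (20W+56)k \big) \frac{\log m}{r_1}
\leq 8W\rho K \frac{\log m}{r_1} = \rho^2 (4\rho)^{k+1} K \log m .$$
The theorem follows, because
$K \leq 2J^{1/k} \leq 8 (\log\log N)^{1/k}$, $8\rho^2 \leq (4\rho)^2$ and
$4\rho \leq 288k^2 \leq (17k)^2$. \hfill $\Box$

\medskip

\noindent {\sf Proof of Theorem \ref{main}.}
Assume $\ph \neq 0$. Identify each $x \in L$ with the set
$L_{\leq x} = \{ y \in L \mid y \leq x\}$, and extend $\ph$ by zero to $2^L$.
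A set $T \subseteq L$ is contained in $L_{\leq x}$ if and only if
$\bigvee T \leq x$, where $\bigvee \emptyset = \hat{0}$. Hence
$B(\ph) = \max_{y \in L} |\sum_{x \geq y} \ph(x)|$, and we must show that
$h(\ph) \leq E(m) \log m$.

Let $|\ph(S_0)| = \|\ph\|_\infty$. For each $S \supsetneq S_0$ in the support
of $\ph$ choose one element of $S \setminus S_0$, and let $R$ be the set of
chosen elements. Then $|R| < m$ and $\ph_{S_0,R}(\emptyset) = \ph(S_0)$. By
\eqref{minor} this gives $h(\ph) \leq h(\ph_{S_0,R})$. Now apply Theorem
\ref{boolean} to $\ph_{S_0,R}$, with $N = m$ and the best value of $k$.
\hfill $\Box$

\medskip

\noindent {\sf Proof of Corollary \ref{moebius}.}
Apply Theorem \ref{main} to $\ph(x) = \mu(x,\hat{1})$. The sum of this
function over $x \geq y$ is $1$ for $y = \hat{1}$ and $0$ otherwise.
\hfill $\Box$

\medskip

Two standard examples mark the limits of what can be expected.

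\begin{ex}
Stack $r$ antichains of size $5$ on top of each other and add a bottom and a
top element. This poset has $5r+2$ elements and
$|\mu(\hat{0},\hat{1})| = 4^r$, see \cite{Z}. So Theorem \ref{main} fails
badly for bounded posets in general. The lattice property was used only to
identify $B(\ph)$, through the fact that an intersection of principal filters
is again a principal filter.
\end{ex}

\begin{ex} \label{subspace}
The lattice of subspaces of $\FF_2^{\,r}$ has $n = 2^{r^2/4 + O(r)}$
elements and $|\mu(\hat{0},\hat{1})| = 2^{r(r-1)/2}$. Hence $E(m)$ cannot be
replaced by a constant smaller than $2$ in Theorem \ref{main} or Corollary
\ref{moebius}. If $f(n)$ denotes the maximum of $|\mu(\hat{0},\hat{1})|$ over
lattices with at most $n$ elements, then altogether
$$2 - o(1) \leq \frac{\log f(n)}{\log n} \leq (\log\log n)^{o(1)} .$$
\end{ex}

\section{Inclusion-exclusion and sparse polynomials} \label{applications}

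Corollary \ref{sieve} is the dual form of Theorem \ref{main}. To see this we
translate \eqref{ie} into linear algebra, as is done in \cite{GMPST}.

Let $V = \{1, \ldots, N\}$. Each region of the Venn diagram is described by
the nonempty set $S \subseteq V$ of those $i$ for which $F_i$ contains it.
Let $\X$ be the family of these sets. On the region described by $S$ the
indicator function of $\bigcap_{i \in T} F_i$ has the value $x^T(S)$, and
outside $F_1 \cup \cdots \cup F_N$ both sides of \eqref{ie} vanish. Thus
\eqref{ie} is equivalent to
\begin{equation} \label{linear}
\sum_{T \neq \emptyset} \alpha_T\, x^T(S) = 1 \qquad
\mbox{for all } S \in \X .
\end{equation}

\noindent {\sf Proof of Corollary \ref{sieve}.}
The family $\X_0 = \X \cup \{\emptyset\}$ has at most $m$ members. Let
$C \subseteq \RR^{\X_0}$ be the convex hull of the restrictions of the
functions $\pm x^T$, $T \subseteq V$, and let $\chi \in \RR^{\X_0}$ be the
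indicator function of $\emptyset$. Theorem \ref{main} for the lattice $2^V$
shows that every $\ph \in \RR^{\X_0}$ satisfies
$$\langle \ph, \chi \rangle = \ph(\emptyset) \leq m^{E(m)} B(\ph)
= m^{E(m)} \max_{c \in C}\, \langle \ph, c \rangle .$$
So no hyperplane separates $\chi$ from the polytope $m^{E(m)} C$, and
therefore $\chi$ lies in it. This means that there is a function
$g = \sum_T c_T x^T$ of weight at most $m^{E(m)}$ that vanishes on $\X$ and
has $c_\emptyset = g(\emptyset) = 1$. Then $\alpha_T = -c_T$ solves
\eqref{linear}.

Among the solutions of \eqref{linear} that minimize $\sum |\alpha_T|$, choose
one with the fewest nonzero entries. Suppose that the monomials occurring in
it are linearly dependent on $\X$, and add a real multiple of a dependence to
$\alpha$. Until an entry reaches zero, $\sum |\alpha_T|$ is an affine
function of the multiple, and by minimality it is constant. We thus reach a
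minimizer with fewer nonzero entries, which is impossible. Hence at most
$|\X| < m$ of the $\alpha_T$ are nonzero. \hfill $\Box$

\medskip

If $16 \leq N \leq m$, then Theorem \ref{boolean} can be used in this proof
instead of Theorem \ref{main}. This gives $\sum |\alpha_T| \leq m^{E(N)}$,
which may be compared directly with the bound $m^{O(\log^2 N)}$ of
\cite{GMPST}.

\medskip

\noindent {\sf Proof of Corollary \ref{sparse}.}
Write $f = \sum_{a \in \NN^d} c_a t^a$, and order $\NN^d$ componentwise. In
case (i) let $P = \{0,1\}^d$. For $b \in P$ the sum $\sum_{a \leq b} c_a$
equals $f(b)$. In case (ii) let $P = \{0, \ldots, r\}^d$ be a box containing
all exponents of $f$. For $b \in P$ the sum $\sum_{a \leq b} c_a$ is the
coefficient of $t^b$ in the Hilbert series, which is $0$ or $1$. In both
cases these sums have absolute value at most $1$. The assertion follows from
Theorem \ref{main}, applied to the function $a \mapsto c_a$ on the order dual
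of $P$. \hfill $\Box$

\section{Some open problems} \label{problems}

Our results leave several things undecided, beginning with the exact answer
to the extremal problem.

\begin{enumerate}

\item[(1)]
The factor $(17k)^{2k+6}$ in Theorem \ref{boolean} comes from the geometric
spacing of the exponents $p_1, \ldots, p_k$. The spacing is needed in case
(b) of Lemma \ref{step}, where the gain in one spread has to outweigh the
losses in all the others. It prevents us from reaching a constant exponent.

\noindent {\sf Question:} Is $|\mu(\hat{0},\hat{1})|$ bounded by a polynomial
in the number of elements of the lattice? Is the exponent $2$ of Example
\ref{subspace} the true one?

\smallskip

\item[(2)]
Theorem \ref{main} counts only the support of $\ph$, so it could conceivably
require a larger exponent than the first part of Corollary \ref{moebius}. For
the related problem of noisy population recovery, a bound of the form
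$m^{O(\log\log m)}$ due to Lovett and Zhang \cite{LZ} was made polynomial by
De, Saks and Tang \cite{DST}.

\noindent {\sf Question:} Does Theorem \ref{main} hold with a constant in
place of $E(m)$?

\smallskip

\item[(3)]
The number $\mu(\hat{0},\hat{1})$ is the reduced Euler characteristic of the
order complex of $L \setminus \{\hat{0},\hat{1}\}$. Our argument works with
signed sums and does not see the individual homology groups.

\noindent {\sf Question:} Is the sum of the Betti numbers of this complex
also at most $n^{(\log\log n)^{o(1)}}$, where $n = |L|$?

\smallskip

\item[(4)]
The coefficients in Corollary \ref{sieve} are real numbers found by a
separation argument. Those in \cite{GMPST} are $\pm 1$, and they come with an
algorithm.

\noindent {\sf Question:} Can the bound $m^{(\log\log m)^{o(1)}}$ be achieved
with integer coefficients? Can such a formula be computed in comparable time?

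\end{enumerate}

\end{document}
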